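# Non-Kähler Calabi–Yau threefolds with arbitrary fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely presented group $G$ is the fundamental group of a compact complex threefold with holomorphically trivial canonical bundle. The threefold can be chosen balanced, with arbitrarily large $b_2$. If $G$ has finite abelianization, it can also be chosen to satisfy the $\partial\bar\partial$-lemma. This answers a question of Khelifati and disproves the conjecture that Calabi–Yau $\partial\bar\partial$-manifolds have amenable fundamental group.

## 1. Introduction

### Previous results

Taubes [Ta] proved that every finitely presented group is the fundamental group of a compact complex threefold. Panov and Petrunin [PP] gave a second proof. Both proofs use twistor spaces, whose canonical bundle is negative on the twistor lines.

Fine and Panov [FP2] realized every finitely presented group by a *symplectic* six-manifold with $c_1=0$ and arbitrarily large $b_2$. To our knowledge, the holomorphic analogue has been open in every dimension at least three.

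The groups known to occur for compact complex manifolds with trivial canonical bundle come from special families. They are virtually abelian in the Kähler case. Non-Kähler examples include cocompact lattices in complex Lie groups such as $\mathrm{SL}_2(\mathbb C)$ [Gh], and the surface groups in Fei's construction [Fe]. Khelifati [Kh] asks which finitely presented non-amenable groups occur, and conjectures that none occurs if the $\partial\bar\partial$-lemma holds.

More is known in the simply connected case. The Clemens–Friedman threefolds have unbounded $b_3$. They are balanced [FLY], and general ones satisfy the $\partial\bar\partial$-lemma [Fr]. Hashimoto–Sano [HS] and Sano [Sa] constructed simply connected examples with unbounded $b_2$. These also satisfy the $\partial\bar\partial$-lemma [Ch]; see also [Le].

### New results

Write $b_1(G)$ for the rank of the abelianization of $G$. A Hermitian form $\omega$ on a threefold is *balanced* if $d(\omega^2)=0$.

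**Theorem A.** *Let $G$ be a finitely presented group. For every sufficiently large integer $s$ there is a compact connected complex threefold $X$ such that:*

1. *$K_X\simeq\mathcal O_X$, $\pi_1(X)\simeq G$ and $b_2(X)\ge 2s$;*
2. *$h^{1,0}(X)=h^{2,0}(X)=0$ and $h^{0,1}(X)=h^{0,2}(X)=b_1(G)$;*
3. *$X$ has a balanced metric;*
4. *if $b_1(G)=0$, then $X$ satisfies the $\partial\bar\partial$-lemma and $h^{1,1}(X)=h^{2,1}(X)=9s$.*

Taking $G=\mathbb Z/2*\mathbb Z/3$ in (4) disproves the conjecture of [Kh].

**Corollary B.** *For every $n\ge3$, every finitely presented group is the fundamental group of a compact complex $n$-fold with trivial canonical bundle.*

The bound is sharp: by Kodaira's classification [Ko], only nilpotent groups occur for $n\le2$.

Sano calls a compact complex manifold $X$ *Calabi–Yau* if $K_X\simeq\mathcal O_X$ and $H^j(X,\mathcal O_X)=H^0(X,\Omega^j_X)=0$ for $0<j<\dim X$. Since $H^1(X,\mathbb Z)$ injects into $H^1(X,\mathcal O_X)$, Theorem A also gives a complete answer for this stricter notion.

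**Corollary C.** *A group is the fundamental group of a Calabi–Yau threefold in Sano's sense if and only if it is finitely presented and has finite abelianization.*

### Method

Our gluing resembles one in [Sa]. Sano glues two pieces along a divisor by a fibre-preserving isomorphism of elliptic fibrations that does not extend over the pieces. This changes the topology and keeps the canonical bundle trivial.

We use a similar twist to glue in the crepant resolution of an elliptic curve of $A_7$ singularities. Our twist is a fibrewise translation on an open set, so no smoothing theorem is needed. It is a multiplicity-one logarithmic transformation in the sense of Kodaira [Ko], and it makes the resolved neighbourhood simply connected.

We apply this to a two-sided quotient of $\mathrm{SL}_2(\mathbb C)$, a variant of the orbifolds of Fine and Panov [FP1]. Its singular curves lie over a link in a $3$-manifold. The twist kills the components of the link in the fundamental group, and we choose these components to be relators of $G$.

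Throughout, forms on an orbifold are invariant forms on its local smooth covers.

## 2. Twisted resolutions

Let $E=\mathbb C/\Lambda$ be an elliptic curve with coordinate $w$. Let $B\subset\mathbb C^2$ be a ball about $0$, with coordinates $z=(x,y)$. For $k\ge2$, let $\zeta\in\mu_k$ act by $(\zeta x,\zeta^{-1}y)$. Put
$$U=(B/\mu_k)\times E,\qquad U^\circ=((B\setminus0)/\mu_k)\times E .$$
By the Künneth formula,
$$H^0(U,\Omega^p)\longrightarrow H^{p,1}(U),\quad \varphi\mapsto[\varphi\wedge d\bar w],\quad\text{is an isomorphism.}\tag{2.1}$$

Let $S\to B/\mu_k$ be the minimal resolution. Its exceptional set is a chain $C=C_1\cup\dots\cup C_{k-1}$ of $(-2)$-curves. The surface $S$ is simply connected, and
$$\pi_2(S)=H_2(S,\mathbb Z)=R:=\bigoplus_j\mathbb ZC_j.$$
We extend the intersection form bilinearly to $R_{\mathbb C}$. We have $H^q(S,\mathcal O)=0$ for $q>0$, and $dx\wedge dy$ extends to $S$ without zeros.

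The torus $\mathbb T=U(1)^2$ acts on $S$. Let $\alpha$ be a compactly supported $\mathbb T$-invariant $4$-form, and let $f$ be a holomorphic or antiholomorphic function on $S$. Averaging over $\mathbb T$ gives
$$\int_S f\alpha=f(0)\int_S\alpha ,\tag{2.2}$$
where $f(0)$ is the value of $f$ on $C$.

### The twist

Fix $\lambda=\sum\lambda_jC_j$ with $\lambda_j\in\Lambda$. Each map $t\mapsto\frac{\lambda_j}{2\pi i}\log t$ is a holomorphic homomorphism $\mathbb C^*\to E$.

Cover $S$ by open sets $V$ on which $C_j$ has an equation $f_{V,j}$. Glue the products $V\times E$, with fibre coordinates $w_V$, by
$$w_V-w_{V'}=\sum_j\frac{\lambda_j}{2\pi i}\log\frac{f_{V,j}}{f_{V',j}} .$$
The result is a holomorphic principal $E$-bundle $\pi:N=N_\lambda\to S$. Over $S\setminus C$, the $E$-valued function
$$w=w_V-\sum_j\frac{\lambda_j}{2\pi i}\log f_{V,j}\tag{2.3}$$
is independent of $V$. It identifies $\pi^{-1}(S\setminus C)$ with $U^\circ$.

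This identification commutes with the proper maps from $N$ and $U$ to $B/\mu_k$. So we may replace an open subset $U$ of a compact orbifold by $N$, and the result is compact and Hausdorff. It does not change when $B$ is shrunk. For $\lambda=0$ it is the usual crepant resolution. We omit $\pi^*$ from the notation for forms.

### A connection

Let $S_0\subset S$ be the preimage of a smaller closed ball. Choose $\mathbb T$-invariant real functions $u_j$ on $S\setminus C_j$, vanishing outside $S_0$, such that each $u_j-\log|f_{V,j}|^2$ is smooth on $V$.

The form $c_j=\frac1{2\pi i}\partial\bar\partial u_j$ extends smoothly to $S$. By Poincaré–Lelong, it is a compactly supported Poincaré dual of $C_j$. For $\xi=\sum\xi_jC_j\in R_{\mathbb C}$, put $c_\xi=\sum\xi_jc_j$. Then $\int_Sc_\xi\wedge c_{\xi'}=\xi\cdot\xi'$.

By (2.3), the form
$$\theta=dw+\sum_j\frac{\lambda_j}{2\pi i}\,\partial u_j$$
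extends to a smooth $(1,0)$-form on $N$. It equals $dw$ outside $\pi^{-1}(S_0)$. Moreover,
$$d\theta=-c_\lambda,\qquad \bar\partial\bar\theta=0,\qquad \bar\theta-d\bar w\ \text{ is $\bar\partial$-exact on }U^\circ .\tag{2.4}$$

**Lemma 2.1.**

(a) *A nowhere vanishing holomorphic $3$-form on $U$ extends from $U^\circ$ to such a form on $N$.*

(b) *If the map $R\to\Lambda$, $\xi\mapsto\xi\cdot\lambda$, is onto, then $N$ is simply connected.*

(c) *Every holomorphic $1$-form on $U^\circ$ is $\tau_B+f\,dw$, with $\tau_B$ and $f$ holomorphic and $\mu_k$-invariant on $B$. If $f(0)=0$, it extends holomorphically to $N$.*

(d) *The map $f\mapsto[f\bar\theta]$ is an isomorphism $\mathcal O(S)\to H^{0,1}(N)$. Every class in $H^{1,1}(N)$ has the form $[c_\xi+\varphi\wedge\bar\theta]$, with $\xi\in R_{\mathbb C}$ and $\varphi\in H^0(N,\Omega^1)$.*

(e) *Let $\alpha$ be a compactly supported $\mathbb T$-invariant $4$-form on $S$ with $\int_S\alpha=0$. Then $\alpha=d\beta$ for a compactly supported $(2,1)$-form $\beta$.*

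*Proof.* (a) The form is $h(z)\,dx\wedge dy\wedge dw$ with $h$ an invariant unit. By (2.3), it equals $h\,dx\wedge dy\wedge dw_V$.

(b) Up to sign, this map is the boundary map $\pi_2(S)\to\pi_1(E)$ of the bundle.

(c) The first claim follows from the compactness of $E$ and Hartogs' theorem. Write $\tau_B=g\,dx/x+h\,dy/y$, where $g,h$ are invariant and vanish at $0$. The forms $dx/x$, $dy/y$ and $dw$ have at most simple poles along $\pi^{-1}(C)$. The coefficients $g,h,f$ vanish there, so the form has no pole.

(d) The form $\bar\theta$ generates $H^{0,1}$ of each fibre. Hence $1$ and $\bar\theta$ give an isomorphism $\mathcal O_S\oplus\mathcal O_S[-1]\simeq R\pi_*\mathcal O_N$. For a vector bundle $\mathcal V$ on $S$, the projection formula gives
$$H^1(N,\pi^*\mathcal V)=H^1(S,\mathcal V)\oplus H^0(S,\mathcal V)\,\bar\theta .$$
Taking $\mathcal V=\mathcal O_S$ proves the first claim.

The $E$-equivariant bundle $\Omega^1_N$ is $\pi^*\mathcal V$ for an extension $0\to\Omega^1_S\to\mathcal V\to\mathcal O_S\to0$. The map $H^1(S,\Omega^1_S)\to H^1(S,\mathcal V)$ is onto. It remains to show that the $c_j$ span $H^1(S,\Omega_S^1)$.

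Let $C_0,C_k$ be the strict transforms of the coordinate axes. Since the resolution is toric, the residue sequence reads
$$0\to\Omega^1_S\to\mathcal O_S\tfrac{dx}x\oplus\mathcal O_S\tfrac{dy}y\to\bigoplus_{j=0}^k\mathcal O_{C_j}\to0 .$$
So $H^1(S,\Omega^1_S)$ is the cokernel of the residue map on global sections. Holomorphic functions on $C_0$ and $C_k$ extend to $S$, so the residues along these two curves can be prescribed arbitrarily. The cokernel is therefore spanned by the constants on $C_1,\dots,C_{k-1}$. These map to multiples of the classes $[c_j]$.

(e) Since $H^1(S,\mathcal O)=0$, the operator $\bar\partial$ on functions has closed range. Serre duality [Se] then identifies $H^{2,2}_c(S)$ with the continuous dual of $\mathcal O(S)$. By (2.2), $\alpha$ annihilates $\mathcal O(S)$. So $\alpha=\bar\partial\beta$ with $\beta$ compactly supported, and $\partial\beta=0$ by type. ∎

### The twists we use

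For $k=2$ we take $\lambda=0$. For $k=8$ we fix a basis $e_1,e_2$ of $\Lambda$ and take
$$\lambda=e_1C_1+e_2C_4-m(e_1+e_2)C_7,\qquad m\in\mathbb Z_{\ge1}.\tag{2.5}$$
This choice has three properties.

* **(T1)** $C_2\cdot\lambda=e_1$ and $C_3\cdot\lambda=e_2$. Hence $N$ is simply connected.
* **(T2)** There are positive integers $n_j$ with $\sum n_j\lambda_j=0$. Take $n_1=n_4=m$ and all other $n_j=1$.
* **(T3)** The number $\lambda\cdot\bar\lambda=-2(|e_1|^2+|e_2|^2+m^2|e_1+e_2|^2)$ takes infinitely many values as $m$ varies.

Property (T2) also holds trivially for $\lambda=0$.

## 3. The orbifold

**Lemma 3.1.** *For every sufficiently large $s$ there are a closed connected oriented $3$-manifold $M$, a link $L\subset M$ with $s$ components, and a positive multiple $n$ of $8$ such that:*

* *$b_1(M)=b_1(G)$;*
* *the quotient of $\pi_1(M)$ by the normal closure of the components of $L$ is $G$;*
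* *the orbifold with underlying space $M$ and cone angle $2\pi/n$ along $L$ is hyperbolic.*

*Proof.* Start with a connected sum $M$ of copies of $S^1\times S^2$ and a surjection $\phi:\pi_1(M)\to G$.

If $b_1(M)>b_1(G)$, some knot $J$ represents an element of $\ker\phi$ that is nonzero in $H_1(M,\mathbb Q)$. By Poincaré duality, $H_1(M\setminus J,\mathbb Q)\simeq H_1(M,\mathbb Q)$. So filling the exterior of $J$ along a longitude lowers $b_1$ by one. The surjection $\pi_1(M\setminus J)\to G$ kills this longitude, so it descends to the new manifold. Repeating, we reach $b_1(M)=b_1(G)$.

Since $G$ is finitely presented, $\ker\phi$ is normally generated by finitely many elements. Represent them by a link, and add trivial components until there are $s$.

By Myers [My, Theorem 1.1], every link in $M$ is homotopic to one whose exterior is Haken, boundary-irreducible, atoroidal and anannular. Let $L$ be such a link. By Thurston's hyperbolization theorem [Th], $M\setminus L$ has a complete hyperbolic metric of finite volume. By the orbifold form of Thurston's hyperbolic Dehn filling theorem [DM], the orbifold with cone angle $2\pi/n$ along $L$ is hyperbolic for all large $n$. ∎

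Let $\Gamma\subset\mathrm{SL}_2(\mathbb C)$ be the preimage of the orbifold fundamental group in $\mathrm{PSL}_2(\mathbb C)$. It is a cocompact lattice.

The preimage of $L$ in $\mathbb H^3$ is a locally finite disjoint union of geodesics, which we call *axes*. Every nontrivial elliptic isometry in the orbifold group rotates about one of them. No element reverses an axis, since it would be a half-turn about a second axis meeting the first.

So the stabilizer $\Gamma_\ell$ of an axis $\ell$ lies in the torus $\mathbb C^*$ fixing its endpoints. It is a cocompact lattice in this torus and contains $\mu_{2n}\supset\mu_{16}$. Modulo $\pm1$, it is generated by a meridian and a longitude of the corresponding component of $L$. Therefore
$$\Gamma/\langle\Gamma_\ell:\ell\text{ an axis}\rangle\simeq G.\tag{3.1}$$

Let $F\subset\mathrm{SU}(2)$ be the binary dihedral group of order $32$. Define
$$W=\Gamma\backslash\mathrm{SL}_2(\mathbb C),\qquad Y=W/F .$$
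Then $W$ is a compact complex manifold. The orbifold $Y$ is the quotient of $\mathrm{SL}_2(\mathbb C)$ by
$$\Pi=(\Gamma\times F)/\{\pm(1,1)\},\qquad(\gamma,f)\cdot g=\gamma gf^{-1}.$$
The bi-invariant holomorphic volume form descends to a form $\Omega$ on $Y$.

**Lemma 3.2.** *The points with nontrivial stabilizer in $\Pi$ map onto $3s$ disjoint elliptic curves $E_a\subset Y$. Each has a neighbourhood $U_a\simeq(B/\mu_{k_a})\times E_a$. There are three curves over each component of $L$, with $k_a=8,2,2$.*

*Proof.* Let $\mathrm{pr}:\mathrm{SL}_2(\mathbb C)\to\mathrm{SL}_2(\mathbb C)/\mathrm{SU}(2)=\mathbb H^3$ be the projection. If a nontrivial $(\gamma,f)\in\Pi$ fixes $g$, then $\gamma=gfg^{-1}\neq\pm1$ fixes $\mathrm{pr}(g)$. So $g$ lies over an axis $\ell$.

After conjugating $\Gamma$, assume that $\ell=\mathrm{pr}(T)$, where $T\simeq\mathbb C^*$ is the diagonal torus. The set $\mathrm{pr}^{-1}(\ell)=T\cdot\mathrm{SU}(2)$ has stabilizer $\Gamma_\ell\times F$. Its cosets $Tg$, with $g\in\mathrm{SU}(2)$, are parametrized by a sphere $S^2$.

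The group $\Gamma_\ell$ acts trivially on this sphere, and $F$ acts through the dihedral rotation group of order $16$. Thus $gFg^{-1}\cap T=\mu_{2k}$, where $k=8,2,2$ on the three exceptional orbits and $k=1$ elsewhere.

Near $Tg$, use the coordinates
$$(t,x,y)\longmapsto\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}\exp\begin{pmatrix}0&x\\y&0\end{pmatrix}g,\qquad t=e^w.\tag{3.2}$$
The stabilizer of $Tg$ consists of the pairs $(\gamma,g^{-1}\epsilon g)$ with $\gamma\in\Gamma_\ell$ and $\epsilon\in\mu_{2k}$. Such a pair acts by
$$(t,x,y)\mapsto(\gamma\epsilon^{-1}t,\ \epsilon^2x,\ \epsilon^{-2}y).\tag{3.3}$$
Since $\mu_{2k}\subset\Gamma_\ell$, the quotient of $\mathbb C^*\times B$ is $(B/\mu_k)\times(\mathbb C^*/\Gamma_\ell)$. The action of $\Pi$ is proper and $\mathbb C^*/\Gamma_\ell$ is compact, so this quotient embeds in $Y$ for small $B$. ∎

**Lemma 3.3.** *We have $h^{0,1}(Y)=h^{3,1}(Y)=b_1(G)$, and*
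$$H^{1,0}(Y)=H^{2,0}(Y)=H^{1,1}(Y)=H^{2,2}(Y)=0.$$

*Proof.* Put $\mathfrak g=\mathfrak{sl}_2(\mathbb C)$. Then
$$H^{p,q}(W)=\textstyle\bigwedge^p\mathfrak g^*\otimes H^{0,q}(W),\qquad H^{p,q}(Y)=H^{p,q}(W)^F.$$

We first show that $H^1(W,\mathbb C)\to H^{0,1}(W)$ is an isomorphism. This is known [Ak], but the proof is short. Let $Z_1,Z_2,Z_3$ be the left-invariant holomorphic vector fields given by an orthonormal basis of $\mathfrak{su}(2)$. The complex of $(0,q)$-forms computes the Lie algebra cohomology $H^q(\bar{\mathfrak g},C^\infty(W))$.

The Casimir operators $P=\sum Z_j^2$ and $\bar P=\sum\bar Z_j^2$ act on the coefficients. They commute with $\bar\partial$ and are adjoint to each other, so they preserve harmonic forms. The Casimir $\bar P$ of $\bar{\mathfrak g}$ acts as zero on $\bar{\mathfrak g}$-cohomology. Hence $P$ acts as zero too.

A finite-dimensional $\mathfrak g$-module with zero Casimir is trivial. So $\partial:H^{0,1}(W)\to H^{1,1}(W)$ vanishes. Also $\partial:H^{1,0}(W)\to H^{2,0}(W)$ is an isomorphism, by the Maurer–Cartan equations. The Frölicher spectral sequence now gives the claim.

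The kernel of $\Gamma\to\pi_1(M)$ is generated by torsion elements, so $b_1(W)=b_1(M)=b_1(G)$. The group $F$ acts trivially on $H^1(W,\mathbb C)$, because its action extends to the connected group $\mathrm{SU}(2)$. It fixes no nonzero vector in $\mathfrak g^*\simeq\bigwedge^2\mathfrak g^*$. This proves the assertions with $q\le1$. Serre duality gives $H^{2,2}(Y)=0$. ∎

## 4. The threefold and its fundamental group

Take the neighbourhoods $U_a$ disjoint. Define $X$ by replacing each $U_a$ with $N_a=N_{\lambda_a}$. Here $\lambda_a=0$ if $k_a=2$, and $\lambda_a$ is given by (2.5), with an integer $m_a\ge1$, if $k_a=8$. The integers $m_a$ are arbitrary until §7.

Put $X^\circ=Y\setminus\bigcup E_a$. This is an open subset of both $X$ and $Y$.

**Proof of Theorem A(1).** By Lemma 2.1(a), $\Omega$ extends to a nowhere vanishing holomorphic $3$-form on $X$.

The preimage of $X^\circ$ in $\mathrm{SL}_2(\mathbb C)$ is the complement of a closed submanifold of real codimension four. It is therefore simply connected. Since $\Pi$ acts freely on it, $\pi_1(X^\circ)=\Pi$.

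Each map $\pi_1(U_a^\circ)\to\pi_1(N_a)$ is onto, because $U_a^\circ$ is the complement of a divisor. By van Kampen's theorem, $\pi_1(X)$ is obtained from $\Pi$ by killing the images of the kernels of these maps. We read off these images from (3.3).

* If $k_a=8$, then $N_a$ is simply connected by (T1). So we kill the whole stabilizer of the coset $Tg$. It is generated by $\Gamma_\ell\times1$ and the cyclic subgroup of order $16$ in $1\times F$.
* If $k_a=2$, then $N_a=S\times E_a$. So we kill the stabilizer of a point of $Tg$. It is generated by a pair $(\gamma,f)$, with $\gamma\in\Gamma_\ell$ and $f$ outside that cyclic subgroup.

These elements normally generate the same subgroup as $1\times F$ together with all the $\Gamma_\ell\times1$. By (3.1), $\pi_1(X)\simeq G$.

The $2s$ curves with $k_a=2$ give disjoint divisors $C_1\times E_a$ in $X$. Each has intersection number $-2$ with its own ruling and $0$ with the rulings of the others. Hence $b_2(X)\ge2s$. ∎

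The threefold $X$ is never Kähler, since by (T1) the surface $\pi^{-1}(C_2)$ in a twisted piece is a Hopf surface.

**Proof of Corollary B.** For $n\ge5$, multiply $X$ by a smooth hypersurface of degree $n$ in $\mathbb P^{n-1}$. This hypersurface is simply connected and has trivial canonical bundle.

For $n=4$, fix a twisted piece $N_a$ and let $D_j=\pi^{-1}(C_j)\subset X$. Let $E'$ be an elliptic curve with lattice basis $e_1',e_2'$. The gluing formula of §2, applied on $X$ to $e'_1D_5+e'_2D_6$, gives a principal $E'$-bundle $X'\to X$. Its canonical bundle is the pullback of $K_X$, so it is trivial.

The classes $C_3-C_5$ and $2C_3+C_4$ are orthogonal to $\lambda_a$, so they lift to $\pi_2(N_a)$. Their intersection numbers with $(D_5,D_6)$ are $(2,-1)$ and $(1,0)$. Thus $\pi_2(X)\to\pi_1(E')$ is onto, and $\pi_1(X')\simeq G$. ∎

## 5. Hodge numbers

**Proof of Theorem A(2).** A holomorphic form on $X$ restricts to $X^\circ$ and then extends to $Y$ by Hartogs' theorem. So Lemma 3.3 gives $h^{1,0}(X)=h^{2,0}(X)=0$.

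We have $\mathcal O(N_a)=\mathcal O(U_a^\circ)=\mathcal O(U_a)$. The Mayer–Vietoris sequence therefore gives
$$H^{0,1}(X)=\ker\Big(H^{0,1}(X^\circ)\oplus\bigoplus_aH^{0,1}(N_a)\to\bigoplus_aH^{0,1}(U_a^\circ)\Big).$$
The same formula holds for $Y$, with $U_a$ in place of $N_a$.

By Lemma 2.1(d) and (2.1), the map $[f\bar\theta]\mapsto[f\,d\bar w]$ is an isomorphism $H^{0,1}(N_a)\to H^{0,1}(U_a)$. By (2.4), it commutes with restriction to $U_a^\circ$. Thus $h^{0,1}(X)=h^{0,1}(Y)=b_1(G)$. Serre duality and $K_X\simeq\mathcal O_X$ give $h^{0,2}(X)=h^{0,1}(X)$. ∎

Let $R_a$ be the lattice $R$ of the piece $N_a$, and put $\mathcal R=\bigoplus_aR_a\otimes\mathbb C$. Its dimension is
$$r=(7+1+1)s=9s.$$
For $\xi=(\xi_a)\in\mathcal R$, extending by zero gives a closed $(1,1)$-form $c_\xi=\sum_ac_{\xi_a}$ on $X$.

**Lemma 5.1.** *The classes $[c_\xi]$ span $H^{1,1}(X)$. In particular, $h^{1,1}(X)\le r$.*

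*Proof.* Let $\alpha\in H^{1,1}(X)$. By Lemma 2.1(d), after subtracting some $[c_\xi]$ we have $\alpha|_{N_a}=[\varphi_a\wedge\bar\theta]$, with $\varphi_a$ holomorphic.

The form $\varphi_a|_{U_a^\circ}$ extends to $U_a$. By (2.4), the classes $\alpha|_{X^\circ}$ and $[\varphi_a\wedge d\bar w]\in H^{1,1}(U_a)$ agree on $U_a^\circ$. So they are restrictions of a class in $H^{1,1}(Y)=0$. Hence $\alpha|_{X^\circ}=0$, and $\varphi_a=0$ by (2.1).

Thus $\alpha$ lies in the image of the Mayer–Vietoris coboundary
$$\delta:\bigoplus_aH^0(U_a^\circ,\Omega^1)\to H^{1,1}(X).$$
By Lemma 2.1(c), this image is spanned by the classes $\delta(dw)$, one for each $a$. Write $dw=\theta-(\theta-dw)$. The first term is smooth on $N_a$, and the second extends by zero to $X^\circ$. So $\delta(dw)=\pm[\bar\partial\theta]=\mp[c_{\lambda_a}]$. ∎

## 6. Balanced metrics

By Michelsohn [Mi], every positive $(2,2)$-form on a threefold is the square of a Hermitian form. To prove Theorem A(3), it therefore suffices to construct a closed positive $(2,2)$-form. We glue such forms by cutting off potentials, as in [FLY]. The local model adapts the ansatz of Goldstein and Prokushkin [GP].

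**Step 1: a form on $Y$ that is constant near each $E_a$.** Take left-invariant holomorphic $1$-forms $\vartheta_j$, dual to a basis of $\mathfrak{su}(2)$, with $d\vartheta_1=\vartheta_2\wedge\vartheta_3$ and cyclically. The Hermitian form $\omega=i\sum\vartheta_j\wedge\bar\vartheta_j$ is right $\mathrm{SU}(2)$-invariant, so it descends to $Y$. It satisfies
$$2i\partial\bar\partial\omega=2\sum d\vartheta_j\wedge d\bar\vartheta_j=\omega^2 .$$

In the coordinates (3.2), the coefficients of $\omega$ depend only on $z$. At $z=0$, it is a positive combination of $i\,dw\wedge d\bar w$ and $\eta_0=i\partial\bar\partial|z|^2$.

Let $\omega'$ be the Taylor polynomial of $\omega$ of degree two in $(z,\bar z)$. Let $\chi$ be a cut-off function equal to $1$ near $0$. Since $\omega-\omega'$ vanishes to third order, the closed form
$$\Phi_Y=\omega^2-2i\partial\bar\partial\big(\chi(|z|/\varepsilon)(\omega-\omega')\big)$$
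differs from $\omega^2$ by $O(\varepsilon)$. So it is positive for small $\varepsilon$.

Near $z=0$, it equals $2i\partial\bar\partial\omega'$. This form has constant coefficients, equal to those of $\omega^2$ at $z=0$. Make this change near every $E_a$ and shrink $B$. On each $U_a$ we then have
$$\Phi_Y=A\eta_0^2+A'\eta_0\wedge i\,dw\wedge d\bar w,\qquad A,A'>0 .$$

**Step 2: a Kähler form on $S$.** Fix one piece $N$, and take the integers $n_j$ of (T2). After rescaling them, there is $\xi\in R$ with $\xi\cdot C_j=n_j$ for all $j$.

The line bundle $\mathcal O_S(\xi)$ is relatively ample over $B/\mu_k$ and trivial off $C$. So it has a metric whose Chern form $\eta_1$ is compactly supported and positive on $\{|z|^2\le2\rho\}$, for some small $\rho>0$.

Choose a smooth convex function $h$ with $h=0$ on $[0,\rho]$, $h'>0$ on $(\rho,\infty)$, and $h'=A'$ on $[2\rho,\infty)$. For small $\varepsilon'>0$, the form
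$$\eta=i\partial\bar\partial h(|z|^2)+\varepsilon'\eta_1$$
is Kähler on $S$ and equals $A'\eta_0$ outside a compact set. Average it over $\mathbb T$. Then
$$\int_S\eta\wedge c_\lambda=\varepsilon'\sum n_j\lambda_j=0 .$$
By Lemma 2.1(e), $\eta\wedge c_\lambda=d\beta$ for a compactly supported $(2,1)$-form $\beta$.

**Step 3: a form on $N$.** Let $\kappa$ be a positive volume form on $S$ that equals $A\eta_0^2$ outside a compact set. Consider the real $(2,2)$-form
$$\Phi=\kappa+\eta\wedge i\theta\wedge\bar\theta+i\beta\wedge\bar\theta-i\bar\beta\wedge\theta .$$
Forms of degree five on $S$ vanish, so (2.4) gives
$$d\Phi=i(d\beta-\eta\wedge c_\lambda)\wedge\bar\theta-i(d\bar\beta-\eta\wedge\overline{c_\lambda})\wedge\theta=0 .$$

Write a $(1,0)$-covector as $\alpha=\alpha_0+t\theta$, with $\alpha_0$ pulled back from $S$. Then
$$\Phi\wedge i\alpha\wedge\bar\alpha=\Big(\eta\wedge i\alpha_0\wedge\bar\alpha_0+|t|^2\kappa+O(|\beta||t||\alpha_0|)\Big)\wedge i\theta\wedge\bar\theta ,$$
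where the last term does not depend on $\kappa$. So $\Phi$ is positive if $\kappa$ is large enough on the support of $\beta$.

Outside a compact subset of $N$ we have $\Phi=\Phi_Y$. These forms therefore glue to a closed positive $(2,2)$-form on $X$. This proves Theorem A(3). ∎

## 7. The $\partial\bar\partial$-lemma

Assume now that $b_1(G)=0$. We prove Theorem A(4) for a suitable choice of the $m_a$.

The Euler characteristic of $X$ is zero. Indeed, $X^\circ$ is a free finite quotient of the parallelizable manifold $W$ with finitely many disjoint elliptic curves removed, and the $N_a$ and $U_a^\circ$ are torus bundles. By Theorem A(2) and Serre duality, the Euler characteristic also equals $2(h^{1,1}-h^{2,1})$. Lemma 5.1 gives
$$h^{2,1}(X)=h^{1,1}(X)\le r.\tag{7.1}$$

Write $\mathrm{Fil}^\bullet$ for the Hodge filtration. Thus a $3$-form lies in $\mathrm{Fil}^2$ if it has type $(3,0)+(2,1)$. On $3$-forms, consider the Hermitian form
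$$Q(\Psi,\Psi')=i\int\Psi\wedge\overline{\Psi'}.$$
We will construct an $(r+1)$-dimensional space of closed forms in $\mathrm{Fil}^2$ on which $Q$ is nondegenerate.

### Step 1: forms on $Y$ that do not depend on the twists

For each $a$, choose an intermediate ball $B_1\Subset B$ whose preimage in $S$ contains $S_0$. Choose a $\mathbb T$-invariant $4$-form $\nu_a$ on $S$ of integral $1$, compactly supported over $B\setminus\overline{B_1}$. It defines a closed $(2,2)$-form on both $Y$ and $X$.

By Lemma 3.3, $H^{2,2}(Y)=H^{3,1}(Y)=0$. Solve $\bar\partial\psi^{2,1}=\nu_a$, and then $\bar\partial\psi^{3,0}=-\partial\psi^{2,1}$. After adding a multiple of $\Omega$, we obtain a $3$-form $\psi_a\in\mathrm{Fil}^2$ on $Y$ with
$$d\psi_a=\nu_a,\qquad Q(\psi_a,\Omega)=0 .$$

We claim that we can also arrange the following. In each $U_b$, near the part lying over the image of $S_0$,
$$\psi_a=d(\tau\wedge d\bar w),\qquad\tau=\tau_B+f\,dw\ \text{ holomorphic},\quad f(0)=0 .\tag{7.2}$$

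To see this, work on $(B_1/\mu_k)\times E_b$, where $\psi_a$ is closed. By (2.1),
$$\psi_a=d\gamma+\varphi\wedge d\bar w+\psi',$$
where $\gamma$ has type $(2,0)$, $\varphi$ is a holomorphic $2$-form, and $\psi'$ has type $(3,0)$. Closedness gives $d\varphi\wedge d\bar w+\bar\partial\psi'=0$. By (2.1) again, $d\varphi=0$ and $\psi'$ is holomorphic.

Now apply the holomorphic Poincaré lemma on $B_1$ and average over $\mu_k$. This gives $\psi'=d(\tau'\wedge dw)$ with $\tau'$ holomorphic, so $\psi'$ can be absorbed into $d\gamma$. It also gives $\varphi=d(\tau_B+f\,dw)$ with $f(0)=0$. Subtracting $d(\chi\gamma)$ from $\psi_a$, for a suitable cut-off $\chi$, proves the claim and preserves the other properties of $\psi_a$.

Put $h_{ab}=Q(\psi_a,\psi_b)$, computed on $Y$. These numbers do not depend on the $m_a$.

### Step 2: transfer to $X$

By Lemma 2.1(c), each form $\tau$ in (7.2) is holomorphic on the corresponding part of $N_b$. Define $\tilde\psi_a$ on $X$ by replacing each expression $d(\tau\wedge d\bar w)$ with $d(\tau\wedge\bar\theta)$. The new expression has type $(2,1)$ and agrees with the old one outside $\pi^{-1}(S_0)$.

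So $\tilde\psi_a$ is a smooth form in $\mathrm{Fil}^2$, and
$$d\tilde\psi_a=\nu_a,\qquad Q(\tilde\psi_a,\Omega)=0,\qquad Q(\tilde\psi_a,\tilde\psi_b)=h_{ab}.\tag{7.3}$$
The second equality holds because the $(3,0)$-part has not changed. For the third, apply Stokes' theorem over a ball slightly larger than the one defining $S_0$. The integrals over the modified regions of $X$ and $Y$ become the same boundary integral.

### Step 3: closed forms and their pairings

For $\xi=(\xi_a)\in\mathcal R$, put $p_a=\xi_a\cdot\lambda_a$. By Lemma 2.1(e), there are compactly supported $(2,1)$-forms $\beta_a$ on $S$, chosen linearly in $\xi_a$, with
$$d\beta_a=c_{\xi_a}\wedge c_{\lambda_a}-p_a\nu_a .$$
The $(2,1)$-form $\Xi_a=c_{\xi_a}\wedge\theta+\beta_a$ has compact support in $N_a$, and $d\Xi_a=-p_a\nu_a$. Hence
$$\Psi_\xi=\sum_a(\Xi_a+p_a\tilde\psi_a)$$
is a closed form in $\mathrm{Fil}^2$, with $Q(\Psi_\xi,\Omega)=0$.

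We claim that $Q(\Xi_a,\tilde\psi_b)=0$ for all $a,b$. We treat the two summands of $\Xi_a$ separately.

Near the support of $c_{\xi_a}$ we have $\tilde\psi_b=d(\tau\wedge\bar\theta)$, and $\tau\equiv f\theta$ modulo forms from $S$. Stokes' theorem gives
$$\int_{N_a}c_{\xi_a}\wedge\theta\wedge d(\bar\tau\wedge\theta)=-\int_{N_a}\bar f\,c_{\xi_a}\wedge c_{\lambda_a}\wedge\bar\theta\wedge\theta .$$
This vanishes by (2.2), because $f(0)=0$.

Next, the fibre integral $\pi_*\tilde\psi_b$ is a $(1,0)$-form on $S$. It is closed, because $d\tilde\psi_b|_{N_a}$ is pulled back from $S$. Since $S$ is simply connected, it equals $dg$ for a holomorphic function $g$. Therefore
$$\int_{N_a}\beta_a\wedge\overline{\tilde\psi_b}=\pm\int_S\bar g\,d\beta_a .$$
This also vanishes by (2.2), because $d\beta_a$ is $\mathbb T$-invariant with integral zero. The claim follows.

In $Q(\Xi_a,\Xi'_a)$, every term containing $\beta_a$ or $\beta_a'$ has degree at least five on $S$, so it vanishes. Put $A_a=\int_{E_a}i\,dw\wedge d\bar w>0$. Using (7.3), we obtain
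$$Q(\Psi_\xi,\Psi_{\xi'})=\sum_aA_a\,\xi_a\cdot\overline{\xi'_a}+\sum_{a,b}h_{ab}\,(\xi_a\cdot\lambda_a)\,\overline{(\xi'_b\cdot\lambda_b)} .\tag{7.4}$$

### Step 4: choosing the twists

Suppose that $\xi$ lies in the radical of (7.4). The intersection form on each $R_b$ is nondegenerate, so
$$A_b\xi_b=-\Big(\sum_ah_{ab}p_a\Big)\bar\lambda_b\quad\text{for every }b.\tag{7.5}$$
Pairing with $\lambda_b$ gives
$$p_b=q_b\sum_ah_{ab}p_a,\qquad q_b:=-\frac{\lambda_b\cdot\bar\lambda_b}{A_b}.$$
If $\det(\delta_{ab}-h_{ab}q_b)\ne0$, then all $p_a$ vanish, and (7.5) gives $\xi=0$.

We have $q_b=0$ when $k_b=2$. The determinant is a polynomial in the remaining $q_b$. Its coefficients do not depend on the twists, and its constant term is $1$. By (T3), these $q_b$ range independently over infinite sets as the $m_b$ vary. We can therefore choose the $m_b$ so that the determinant is nonzero. With this choice, (7.4) is nondegenerate.

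### Step 5: conclusion

Let $V\subset\mathrm{Fil}^2H^3(X,\mathbb C)$ be spanned by $[\Omega]$ and the classes $[\Psi_\xi]$. By Steps 3 and 4, $\dim V=r+1$ and $Q|_V$ is nondegenerate.

The product of two $3$-forms in $\overline{\mathrm{Fil}^2}$ is zero. So $V\cap\bar V$ lies in the radical of $Q|_V$, and hence $V\cap\bar V=0$. By (7.1) and the Frölicher inequality,
$$2r+2\le b_3(X)\le2+2h^{2,1}(X)\le2r+2 .$$
Thus $h^{1,1}(X)=h^{2,1}(X)=r=9s$, and $V=\mathrm{Fil}^2H^3$.

Equality also shows that no nonzero Frölicher differential enters or leaves total degree $3$. The $E_1$-terms of total degrees $1$ and $5$ vanish. Every differential has its source or its target in odd degree, so the spectral sequence degenerates at $E_1$.

In even degree $2p$, the only nonzero Hodge number is $h^{p,p}$. So the Hodge filtration is opposed to its conjugate in these degrees.

In degree three we have $H^3=V\oplus\bar V=\mathrm{Fil}^2\oplus\overline{\mathrm{Fil}^2}$. The hyperplane $\overline{\mathrm{Fil}^1}$ is annihilated by cup product with $[\bar\Omega]$, whereas $[\Omega]$ is not. Hence also $H^3=\mathrm{Fil}^3\oplus\overline{\mathrm{Fil}^1}$.

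By [DGMS, §5], the $\partial\bar\partial$-lemma holds exactly when the Frölicher spectral sequence degenerates at $E_1$ and the Hodge filtration is opposed to its conjugate in every degree. This proves (4). Parts (1)–(3) hold for every choice of the $m_a$, so Theorem A is proved. ∎

## References

[Ak] D. Akhiezer, *Group actions on the Dolbeault cohomology of homogeneous manifolds*, Math. Z. 226 (1997).

[Ch] K.-W. Chen, *On the Hodge structures of global smoothings of normal crossing varieties*, arXiv:2404.19229.

[DGMS] P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, *Real homotopy theory of Kähler manifolds*, Invent. Math. 29 (1975).

[DM] W. Dunbar, R. Meyerhoff, *Volumes of hyperbolic 3-orbifolds*, Indiana Univ. Math. J. 43 (1994).

[Fe] T. Fei, *A construction of non-Kähler Calabi–Yau manifolds and new solutions to the Strominger system*, Adv. Math. 302 (2016).

[FP1] J. Fine, D. Panov, *Hyperbolic geometry and non-Kähler manifolds with trivial canonical bundle*, Geom. Topol. 14 (2010); arXiv:0905.3237.

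[FP2] J. Fine, D. Panov, *The diversity of symplectic Calabi–Yau six-manifolds*, J. Topol. 6 (2013); arXiv:1108.5944.

[Fr] R. Friedman, *The $\partial\bar\partial$-lemma for general Clemens manifolds*, Pure Appl. Math. Q. 15 (2019).

[FLY] J. Fu, J. Li, S.-T. Yau, *Balanced metrics on non-Kähler Calabi–Yau threefolds*, J. Differential Geom. 90 (2012).

[Gh] É. Ghys, *Déformations des structures complexes sur les espaces homogènes de SL(2,C)*, J. Reine Angew. Math. 468 (1995).

[GP] E. Goldstein, S. Prokushkin, *Geometric model for complex non-Kähler manifolds with SU(3) structure*, Comm. Math. Phys. 251 (2004).

[HS] K. Hashimoto, T. Sano, *Examples of non-Kähler Calabi–Yau 3-folds with arbitrarily large $b_2$*, arXiv:1902.01027.

[Kh] A. Khelifati, *Calabi–Yau hyperbolicity*, arXiv:2610.37996.

[Ko] K. Kodaira, *On the structure of compact complex analytic surfaces, I*, Amer. J. Math. 86 (1964).

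[Le] T.-J. Lee, *Finite distance problem on the moduli of non-Kähler Calabi–Yau $\partial\bar\partial$-threefolds*, arXiv:2404.19125.

[Mi] M. L. Michelsohn, *On the existence of special metrics in complex geometry*, Acta Math. 149 (1982).

[My] R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).

[PP] D. Panov, A. Petrunin, *Telescopic actions*, Geom. Funct. Anal. 22 (2012); arXiv:1104.4814.

[Sa] T. Sano, *Examples of non-Kähler Calabi–Yau manifolds with arbitrarily large $b_2$*, arXiv preprint, February 2021.

[Se] J.-P. Serre, *Un théorème de dualité*, Comment. Math. Helv. 29 (1955).

[Ta] C. H. Taubes, *The existence of anti-self-dual conformal structures*, J. Differential Geom. 36 (1992).

[Th] W. Thurston, *Three-dimensional manifolds, Kleinian groups and hyperbolic geometry*, Bull. Amer. Math. Soc. 6 (1982).
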